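# Soliton resolution for the Novikov equation and its two-component extension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove soliton resolution for conservative solutions of the Novikov equation on the line. Every solution with data in $H^s$, $s\ge 5/4$, splits in $H^1$ into an explicit, possibly infinite, train of peakons, antipeakons and bound peakon–antipeakon clusters, with no radiation. No sign, smallness, weighted decay or spectral assumption is made, and the solution may break. For the two-component Novikov system we prove the corresponding resolution at all nonzero speeds for generic finite-energy data, and we show that it fails for some data.

## 1. Introduction

Let $m=u-u_{xx}$ and $n=v-v_{xx}$. We study the Novikov equation
$$m_t+u^2m_x+3uu_xm=0 \tag{1.1}$$
and the system
$$m_t+(uvm)_x+u_xvm=0,\qquad n_t+(uvn)_x+uv_xn=0, \tag{1.2}$$
which reduces to (1.1) when $u=v$. Equation (1.1) has the peakon and antipeakon solutions $\pm\sqrt c\,e^{-|x-ct|}$.

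### Previous results

Global conservative solutions of (1.1) exist and are unique for data in $\mathcal E=H^1\cap W^{1,4}$ [CCL]. For (1.2) they exist for data in $\Sigma=\{(u,v)\in H^1\times H^1:u_xv_x\in L^2\}$ [HQ, KR1]. Generic regularity and Lipschitz metrics were obtained in [CCCS] and by Karlsen and Rybalko [KR2]. Those results concern bounded time intervals. On long-time behavior, the following was known.

* Multipeakon solutions were computed by Hone, Lundmark and Szmigielski [HLS], and for (1.2) by Chang and Szmigielski [CS]. Kardell and Lundmark [K] found that peakons and antipeakons can form oscillating or logarithmically separating clusters.
* Palacios [P] proved asymptotic stability of peakons and peakon trains under small perturbations with $m_0\ge0$.
* Liu, Luo and Yin [LLY] proved that a solution with data in $H^s$, $s>5/2$, breaks if and only if $m_0$ changes sign. They also showed that, for global strong solutions, the energy to the left of a characteristic tends to zero if $m_0\not\equiv0$ to its right.
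* Riemann–Hilbert asymptotics are available on a nonzero background [YF], which is a different, dispersive regime.

For the Camassa–Holm equation, whose spectrum is real and simple, resolution into peakons is due to Eckhardt and Teschl [ET]; see also [E, Li]. The Novikov spectral problem is of third order and not self-adjoint, and its eigenvalues can be complex or multiple. To our knowledge, resolution was not known for general data even when $m_0\ge0$.

### New results

Write $\mathbf u=u$ and $p\cdot q=pq$ for (1.1). Write $\mathbf u=(u,v)$ and $p\cdot q=\frac12(p_1q_2+p_2q_1)$ for (1.2). Put $p_0=\mathbf u_0-\mathbf u_0'$. The *Lax operator* $\mathcal A$ is the Hilbert–Schmidt operator on $L^2(\mathbb R)$ with kernel
$$
\mathcal A(x,x')=\begin{cases}\frac12\,p_0(x)\cdot p_0(x)\,e^{x-x'},&x<x',\\[2pt] p_0(x)\cdot p_0(x')-\frac12\,p_0(x')\cdot p_0(x')\,e^{x'-x},&x>x'.\end{cases}\tag{1.3}
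$$
Let $c_1>c_2>\cdots$ be the distinct positive real parts of its eigenvalues. We call them the *speeds*. Let $N_j<\infty$ be the number of eigenvalues on the line $\operatorname{Re}\lambda=c_j$, counted with algebraic multiplicity.

A *soliton of speed $c$ and order $N$* is one of the explicit conservative solutions constructed in Section 5. Except at isolated collision times it is a multipeakon
$$\sum_{k=1}^N\mathbf m_k(t)e^{-|x-x_k(t)|},\qquad x_k(t)=ct+O(\log t).$$
For $N=1$ it is a single traveling peak. For $N=2$ with eigenvalues $c\pm i\omega$, $\omega\neq0$, it is a *breather*, periodic in the frame moving at speed $c$.

**Theorem 1.** Let $u$ be the conservative solution of (1.1) with $u_0\in\mathcal E$. There are solitons $u_j$ of speed $c_j$ and order $N_j$, given explicitly by (6.1), with the following properties.

(a) For every $\varepsilon>0$ that is not a speed,
$$\lim_{t\to\infty}\Big\|u(t)-\sum_{c_j>\varepsilon}u_j(t)\Big\|_{H^1(\varepsilon t,\infty)}=0 .$$

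(b) Suppose that
$$\sum_{k\in\mathbb Z}\|u_0'\|^2_{L^4(k,k+1)}<\infty. \tag{1.4}$$
Then $\|u_0\|_{H^1}^2=2\sum_jN_jc_j$, and for every $J$
$$\lim_{t\to\infty}\Big\|u(t)-\sum_{j\le J}u_j(t)\Big\|^2_{H^1(\mathbb R)}=2\sum_{j>J}N_jc_j .$$
Consequently $u(t)-\sum_{j\le J(t)}u_j(t)\to0$ in $H^1(\mathbb R)$ if $J(t)\to\infty$ slowly enough.

By the local Sobolev embedding $H^{1/4}\subset L^4$, condition (1.4) holds for all $u_0\in H^{5/4}$. This includes all data for which $m_0$ is a finite signed measure. It also holds if $u_0\in H^1$ and $m_0\ge0$, since then $|u_0'|\le u_0$.

**Corollary 2.**

(a) If $u_0\in H^1$ and $m_0\ge0$, every soliton is a single peakon: $u_j=\sqrt{c_j}\,e^{-|x-c_jt-s_j|}$ with $s_j$ constant.

(b) Let $s\ge5/4$. For $u_0$ in a dense $G_\delta$ subset of $H^s$, every $u_j$ is a peakon, an antipeakon or a breather.

For the system we use a nondegeneracy condition.

**(H)** For every $\xi$, each closed $\mathcal A$-invariant subspace of finite codimension in $L^2(\xi,\infty)$ that is orthogonal to $e^{-x}$ is also orthogonal to the components of $p_0$.

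**Theorem 3.** Let $\mathbf u_0\in\Sigma$ satisfy (H). There are solitons $\mathbf u_j$ of (1.2), of speed $c_j$ and order $N_j$, such that for every $\varepsilon>0$ that is not a speed
$$\lim_{t\to\infty}\ \sup_{x\ge\varepsilon t}\Big|\mathbf u(t,x)-\sum_{c_j>\varepsilon}\mathbf u_j(t,x)\Big|=0. \tag{1.5}$$
Condition (H) holds in each of the following cases:

1. always in the scalar case;
2. if every half-line $(\xi,\infty)$ on which $(m_0,n_0)\not\equiv0$ contains an interval where $m_0$ and $n_0$ are continuous and nonvanishing;
3. on a dense $G_\delta$ subset of $\Sigma$.

There are data in $\Sigma$ for which (1.5) fails.

The symmetries $\mathbf u\mapsto\mathbf u(-t,-x)$ and $(u,v)\mapsto(u,-v)(t,-x)$ give the corresponding statements for $t\to-\infty$ and for $x\le-\varepsilon t$.

We do not know whether (1.4) can be dropped from Theorem 1(b). For (1.2) we do not describe the region $x=o(t)$. No resolution into peakons holds there in general, because every pair $(u,0)$ is stationary.

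### Method and credit

We write the conservative flow as a QR flow that remains regular through wave breaking. The QR idea goes back to Symes [Sy] and was used for Camassa–Holm by Li [Li]. For strong scalar solutions before breaking, the analogous identities, and the completeness property behind our energy identity, appear in [LLY]. Taking limits of entire functions along rays is the idea of [ET], and the comparison of cross products in Section 6 is in the spirit of [E]. The main new steps are the localization lemma of Section 4 and the identification of the limit in Section 6. Both allow complex eigenvalues and Jordan blocks.

**Notation.** We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of real $L^2(\mathbb R)$, and extend the latter bilinearly when we complexify. The symbol $\oint$ stands for $\frac1{2\pi i}\oint\cdots d\lambda$. A root space is a generalized eigenspace.

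## 2. The conservative flow as a QR flow

A *state* is a triple $(a,p,b)$ of real functions of a label $\xi\in\mathbb R$, where $p$ has one or two components. We require that
$$e^{-2y(\xi)}=2\int_\xi^\infty b^2$$
defines a map $y$ of $\mathbb R$ onto $\mathbb R$, and that
$$p\in L^2,\qquad g:=ae^{-y}\in L^2,\qquad 2ab=p\cdot p .$$
Put $\alpha=be^y$, so that $y_\xi=\alpha^2$. Define
$$k_x=e^x\,b\,1_{\{y>x\}},\qquad \mathbf u(x)=\langle p,k_x\rangle .$$
Then $\|k_x\|^2=\frac12$, and $(\mathbf u-\mathbf u_x)\circ y=p/\alpha$ where $\alpha\ne0$. In the scalar case $p=0$ where $\alpha=0$, so
$$\|u\|_{H^1}=\|p\|,\qquad \|u\|_{H^1(x,\infty)}\le\|1_{\{y>x\}}p\|. \tag{2.1}$$

The state of an initial datum $\mathbf u_0$ is $(\frac12e^\xi p_0\cdot p_0,\ p_0,\ e^{-\xi})$, for which $y=\xi$. States evolve by
$$\dot a=p\cdot L,\quad \dot p=bL-aR,\quad \dot b=-p\cdot R,\qquad L=\int_{-\infty}^\xi ap,\quad R=\int_\xi^\infty bp. \tag{2.2}$$
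Both (2.2) and $\mathbf u$ are invariant under relabelings $(a,p,b)\mapsto\sqrt{\sigma'}\,(a,p,b)\circ\sigma$.

Let $T$ and $B$ be the operators with kernels $a(\xi)b(\eta)1_{\xi<\eta}$ and $p(\xi)\cdot p(\eta)1_{\eta<\xi}$. The Lax operator of the state is
$$\mathcal A=T-T^*+B .$$
For the state of $\mathbf u_0$ this is (1.3). We have
$$\langle(\mathcal A+\mathcal A^*)f,h\rangle=\langle p,f\rangle\cdot\langle p,h\rangle,\qquad \tfrac12\|g\|^2=\|T\|_{HS}^2\le\|\mathcal A\|_{HS}^2. \tag{2.3}$$

**Proposition 4.** Every state generates a unique global solution of (2.2) with
$$(y-y_0,\ \alpha-\alpha_0,\ p,\ g)\in C^1(\mathbb R;L^\infty\times L^2\times L^2\times L^2).$$
It depends continuously on $(p_0,g_0)$, and $\|p\|$ and $\|g\|$ are bounded uniformly in time. There are orthogonal operators $\mathcal U(t)$ such that
$$p(t)=\mathcal U(t)p_0,\qquad \mathcal A(t)=\mathcal U(t)\mathcal A(0)\mathcal U(t)^* .$$
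The operator $\Phi(t)=\mathcal U(t)e^{t\mathcal A(0)}$ solves $\dot\Phi=B\Phi$. In particular, it maps every $L^2(\xi,\infty)$ onto itself.

*Proof.* Put
$$U=\int_\xi^\infty e^{y(\xi)-y(\eta)}\alpha p\,d\eta,\qquad \Lambda=\int_{-\infty}^\xi e^{y(\eta)-y(\xi)}gp\,d\eta ,$$
and consider
$$\dot y=U\cdot U,\quad\dot\alpha=(U\cdot U)\alpha-p\cdot U,\quad\dot p=\alpha\Lambda-gU,\quad\dot g=p\cdot\Lambda-(U\cdot U)g. \tag{2.4}$$
By Cauchy–Schwarz and Young's inequality in the variable $y_0$, the functions $U$ and $\Lambda$ depend locally Lipschitz continuously on the unknowns, with values in $L^\infty\cap L^2(\alpha_0^2d\xi)$. So (2.4) is a locally Lipschitz ODE in the stated space.

The functions $a=ge^y$ and $b=\alpha e^{-y}$ satisfy (2.2). The constraints persist, because
$$\partial_t(2ab-p\cdot p)=0,\qquad \partial_t\,2\!\int_\xi^\infty b^2=-2R\cdot R=\partial_te^{-2y}.$$
The same computation shows that (2.2) implies (2.4).

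Let $\Omega=T^*-T=B-\mathcal A$. Then $\dot p=\Omega p$. We claim that
$$\dot{\mathcal A}=[\Omega,\mathcal A]=[\Omega,B].$$
The symmetric parts agree by (2.3), so it suffices to compare kernels for $\xi<\eta$. There the kernel of $[T^*,B]$ vanishes, and that of $BT-TB$ is
$$p(\xi)\cdot L(\xi)\,b(\eta)-a(\xi)\,p(\eta)\cdot R(\eta)=\partial_t\big(a(\xi)b(\eta)\big).$$

Now solve $\dot{\mathcal U}=\Omega\,\mathcal U$ with $\mathcal U(0)=1$. This gives the stated identities. By (2.3), $\|p\|$ and $\|g\|$ stay bounded. By (2.4), the other two unknowns then grow at most linearly, so the solution is global. ∎

**Identification with the conservative solution.** The solution of [HQ, KR1], which for $u=v$ is that of [CCL], is defined by the Bressan–Constantin system [KR2, §3.1]. In this paragraph only, we use the notation $(U,V,W,Z,q)$, $P_1$, $P_2$ of that paper. With $f=U^2V-P_1-\partial_xP_2$, the system is
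$$\dot y=UV,\qquad \dot U=-\partial_xP_1-P_2,\qquad \dot W=2f\cos^2\tfrac W2-V\sin^2\tfrac W2,$$
together with the symmetric equations for $V,Z$, and $\dot q/q=(f+V/2)\sin W$ plus the symmetric term.

Write $\sqrt q=\rho\tilde\rho$, where $\dot\rho=\frac12\rho(f+V/2)\sin W$ and $\tilde\rho$ solves the symmetric equation. Set
$$(\omega_0,\omega_1)=\rho(\cos\tfrac W2,\sin\tfrac W2),\qquad(\zeta_0,\zeta_1)=\tilde\rho(\cos\tfrac Z2,\sin\tfrac Z2),$$
$$\omega=U\omega_0-\omega_1,\quad\zeta=V\zeta_0-\zeta_1,\qquad \alpha=\omega_0\zeta_0,\quad p=(\omega\zeta_0,\omega_0\zeta),\quad g=\tfrac12\omega\zeta .$$
Then $\dot\omega_0=\frac12V\omega_1$ and $\dot\omega_1=f\omega_0$. The compatibility relations of [KR2] read
$$y_\xi=\alpha^2,\qquad U_\xi=\omega_0\omega_1\zeta_0^2,\qquad V_\xi=\omega_0^2\zeta_0\zeta_1 .$$
They show that we have a state with $\mathbf u\circ y=(U,V)$.

By definition, $P_1-\partial_xP_1-P_2+\partial_xP_2=\int_{-\infty}^\xi e^{y(\eta)-y(\xi)}h\,d\eta$, where
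$$h=U^2V\alpha^2+U\omega_0\omega_1\zeta_0\zeta_1+\tfrac12\omega_1^2\zeta_0\zeta=gp_1+\tfrac12e^{-y}(e^yU^2V)_\xi .$$
Hence $\dot U-f=\Lambda_1-\frac12U^2V$, and
$$\dot\omega_0=\tfrac12V(U\omega_0-\omega),\qquad\dot\omega=\Lambda_1\omega_0-\tfrac12UV\omega .$$
These equations and their symmetric counterparts give (2.4) by the product rule. After relabeling, uniqueness identifies the two flows.

## 3. Jost functions

Fix a state. Let $\mathcal L$ be the Banach space with norm
$$\|\phi\|_{\mathcal L}=\|e^{-y}\phi\|+\|b\phi\|_{L^1}.$$
Put $\mathcal D=\mathcal L\cap L^2$ and $\ell(\phi)=\int b\phi$. Then $\|a\|_{\mathcal L}\le\|g\|+\|p\|^2$, and
$$\|1_{(-\infty,\xi)}\phi\|\le e^{y(\xi)}\|\phi\|_{\mathcal L},\qquad\|1_{(\xi,\infty)}\phi\|_{\mathcal L}\le2e^{-y(\xi)}\|\phi\|. \tag{3.1}$$
On $\mathcal D$ we have $\mathcal A\phi=V\phi+\ell(\phi)a$, where $V$ is the Volterra operator
$$V\phi(\xi)=\int_{-\infty}^\xi\big(p(\xi)\cdot p(\eta)-b(\xi)a(\eta)-a(\xi)b(\eta)\big)\phi(\eta)\,d\eta .$$
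For an interval $I$ and an operator $K$, write $K_I=1_IK1_I$.

**Lemma 5.** The norms of $V_I$ and $B_I$ on $\mathcal L$ are at most $C(\|p\|_{L^2(I)}^2+\|g\|_{L^2(I)})$. For $|\lambda|\ge\delta>0$, the operator $(\lambda-V)^{-1}$ exists on $\mathcal L$, with norm bounded in terms of $\delta$, $\|p\|$ and $\|g\|$ only.

*Proof.* With $\varphi=e^{-y}\phi$ we have $e^{-y}V\phi=p\cdot J_1-\alpha J_2-gJ_0$, where
$$J_1=\int_{-\infty}^\xi e^{y(\eta)-y(\xi)}p\varphi,\qquad J_2=\int_{-\infty}^\xi e^{2(y(\eta)-y(\xi))}g\varphi,\qquad J_0=\int_{-\infty}^\xi\alpha\varphi .$$
Since $\alpha^2d\xi=dy$,
$$\|J_1\|_\infty,\ \|\alpha J_1\|\le\|p\varphi\|_{L^1},\qquad\|\alpha J_2\|,\ \|\alpha^2J_2\|_{L^1}\le\|g\varphi\|_{L^1},\qquad\|J_0\|_\infty\le\|\alpha\varphi\|_{L^1}.$$
Together with $2\alpha g=p\cdot p$, this gives the first claim.

For the second, split $\mathbb R$ into intervals on which $\|V_I\|\le\delta/2$. Their number is controlled by $\delta$, $\|p\|$ and $\|g\|$. Solve $(\lambda-V)\phi=h$ on these intervals successively, from left to right. ∎

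For $x=y(\xi)$ define
$$\psi(\lambda)=(\lambda-V)^{-1}a,\qquad F(x,\lambda)=1-\int_{-\infty}^\xi b\,\psi(\lambda),\qquad d(\lambda)=1-\ell(\psi(\lambda)).$$
These are entire functions of $1/\lambda$. For a Hilbert–Schmidt operator $K$ with $K+K^*$ of trace class, put
$$\Delta(K)(\lambda)=\det\nolimits_2(1-K/\lambda)\,\exp\big(-\operatorname{tr}(K+K^*)/2\lambda\big).$$
We use the standard properties of the regularized determinant [S, Ch. 9], including
$$\det\nolimits_2\big(1+K+\langle\cdot,h\rangle f\big)=\det\nolimits_2(1+K)\,\big(1+\langle(1+K)^{-1}f,h\rangle\big)\,e^{-\langle f,h\rangle}. \tag{3.2}$$

If $I$ is bounded, then $V_I$ is a Hilbert–Schmidt Volterra operator, so $\det_2(1-V_I/\lambda)=1$. Also $\int_Iab=\frac12\operatorname{tr}(\mathcal A_I+\mathcal A_I^*)$. Hence (3.2) gives $\Delta(\mathcal A_I)=1-\ell((\lambda-V_I)^{-1}1_Ia)$. Exhausting a half-line or the line, first for large $|\lambda|$, we obtain
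$$F(x,\cdot)=\Delta(\mathcal A_{(-\infty,\xi)}),\qquad d=\Delta(\mathcal A). \tag{3.3}$$
Thus $d$ is conserved by the flow. Its zeros are the nonzero eigenvalues of $\mathcal A$, with algebraic multiplicity.

Next, suppose $\lambda\ne0$, $\phi\in L^2$ and $(\lambda-\mathcal A)\phi=h\in\mathcal D$. Then $\phi\in\mathcal D$. Indeed, for $I=(-\infty,\xi)$,
$$(\lambda-\mathcal A_I)1_I\phi=1_Ih+1_Ia\int_\xi^\infty b\phi ,$$
and for very negative $\xi$ the operator $\mathcal A_I$ is small on both $L^2$ and $\mathcal L$. In particular, the root spaces of nonzero eigenvalues lie in $\mathcal D$.

It follows that, for $h\in\mathcal D$ and $\lambda\notin\sigma(\mathcal A)$,
$$(\lambda-\mathcal A)^{-1}h=(\lambda-V)^{-1}h+\ell\big((\lambda-\mathcal A)^{-1}h\big)\psi(\lambda),\qquad \ell\big((\lambda-\mathcal A)^{-1}h\big)=\frac{\ell((\lambda-V)^{-1}h)}{d(\lambda)}. \tag{3.4}$$
Let $f$ lie in a finite sum of such root spaces. Integrating (3.4) over small circles around the eigenvalues gives
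$$f=\oint\ell\big((\lambda-\mathcal A)^{-1}f\big)\,\psi(\lambda). \tag{3.5}$$

Now follow a solution. From here on, $\mathcal A$, $\ell$ and $\psi$ refer to time $0$, and a superscript $t$ refers to time $t$. The space $\mathcal L^t$ equals $\mathcal L$ with an equivalent norm. By Lemma 5, $\Phi(t)$ and $e^{t\mathcal A}$ are isomorphisms of $\mathcal D$. The equation for $b$ says that $\partial_t\ell^t=-\ell^tB$, so
$$\ell^t\Phi(t)=\ell,\qquad \ell^t\,\mathcal U(t)=\ell\,e^{-t\mathcal A}. \tag{3.6}$$
For each $(t,x)$ define
$$\kappa=\mathcal U(t)^*k_x^t,\qquad\Pi=\mathcal U(t)^*1_{\{y(t,\cdot)>x\}}\,\mathcal U(t),\qquad\ell^{t,x}=e^x\ell\,e^{-t\mathcal A},$$
$$F(\lambda)=F^t(x,\lambda),\qquad G(\lambda)=\ell^{t,x}\big((\lambda-\mathcal A)^{-1}\kappa\big).$$
Then
$$\mathbf u(t,x)=\langle p_0,\kappa\rangle,\qquad\|\kappa\|^2=\tfrac12,\qquad\Pi\kappa=\kappa .$$

**Lemma 6.** The functions $F$ and $2\lambda\,d\,G$ are entire in $1/\lambda$ and equal $1$ at $\lambda=\infty$. They are bounded on each set $|\lambda|\ge\delta$, uniformly in $(t,x)$. Moreover, for $f$ as in (3.5),
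$$FG=\langle(\lambda-\mathcal A)^{-1}\kappa,\kappa\rangle,\qquad\langle f,\kappa\rangle=\ell^{t,x}\big(F(\mathcal A)f\big). \tag{3.7}$$

*Proof.* Put $\phi=(\lambda-\mathcal A(t))^{-1}k^t_x$. By (3.6), $G=e^x\ell^t(\phi)$. The first assertions follow from Lemma 5, (3.1), (3.4) and $\ell^t(k^t_x)=\frac12e^{-x}$.

By (3.4), $\phi=\ell^t(\phi)\psi^t$ on $\{y\le x\}$. Therefore
$$\langle\phi,k^t_x\rangle=e^x\Big(\ell^t(\phi)-\int_{y\le x}b\phi\Big)=FG .$$
The same computation, applied to (3.5) at time $t$, gives the second identity. ∎

## 4. Localization of spectral subspaces

Let $\mathcal K$ consist of the vectors in $\ker\mathcal A$ that are orthogonal to the components of $p_0$. By (2.3), $\mathcal A^*$ also vanishes on $\mathcal K$. For $\varepsilon>0$ not a speed, let $X_\varepsilon$ be the sum of the root spaces with $\operatorname{Re}\lambda>\varepsilon$. It is finite-dimensional and orthogonal to $\mathcal K$.

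Given a sequence $(t_n,x_n)$ with $t_n\to\infty$, we write $\kappa_n$, $\Pi_n$, $F_n$, $G_n$ for the objects above.

**Lemma 7.**

(i) If $x_n\le\varepsilon t_n$, then for $f\in X_\varepsilon$
$$\ell^{t_n,x_n}(f)\to0,\qquad\langle f,\kappa_n\rangle\to0,\qquad\Pi_nf\to f .$$

(ii) If $x_n\ge\varepsilon t_n$ and (H) holds, then $\Pi_nh\to0$ for every $h\perp X_\varepsilon+\mathcal K$. In particular $\langle h,\kappa_n\rangle\to0$.

*Proof.* (i) On $X_\varepsilon$ we have $\|e^{-t\mathcal A}\|\le Ce^{-\varepsilon_+t}$ for some $\varepsilon_+>\varepsilon$. This gives the first limit, and (3.7) gives the second. By (3.5) at time $t$ and (3.6),
$$\|\mathcal U(t)f\|_{\mathcal L^t}\le Ce^{-\varepsilon_+t}.$$
Now (3.1) gives the third limit.

(ii) Since $\|\Pi_nh\|^2=\langle\Pi_nh,h\rangle$, it suffices to prove the following: if $\chi_n\in\operatorname{ran}\Pi_n$ and $\chi_n\rightharpoonup\chi$, then $\chi\in X_\varepsilon+\mathcal K$.

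Write $\{y(t_n,\cdot)>x_n\}=(\xi_n,\infty)$. Passing to a subsequence, assume $\xi_n\to\xi_*\in[-\infty,\infty]$. Let $Q$ be the Riesz projection for $\operatorname{Re}\lambda<\varepsilon$. It is given by a contour $\Gamma$ in a half-plane $\operatorname{Re}\lambda\le\varepsilon_-<\varepsilon$. We must show that $Q\chi\in\mathcal K$.

*Step 1: $Q\chi$ vanishes to the left of $\xi_*$.* The vectors $\phi_n=\mathcal U(t_n)\chi_n$ and $h_n=\Phi(t_n)^{-1}\phi_n$ lie in $L^2(\xi_n,\infty)$, and $\chi_n=e^{t_n\mathcal A}h_n$. By (3.6), (3.4) and (3.1),
$$\ell\big((\lambda-\mathcal A)^{-1}h_n\big)=\ell^{t_n}\big((\lambda-\mathcal A(t_n))^{-1}\phi_n\big)=O(e^{-x_n})\qquad\text{on }\Gamma .$$
On $(-\infty,\xi_n)$ the function $(\lambda-V)^{-1}h_n$ vanishes. So on that half-line (3.4) gives
$$Q\chi_n=\oint_\Gamma e^{t_n\lambda}\,\ell\big((\lambda-\mathcal A)^{-1}h_n\big)\,\psi(\lambda).$$
The right side is $O(e^{\varepsilon_-t_n-x_n})$ in $\mathcal L$ and hence tends to zero. Thus $Q\chi\in\mathcal Z_{\xi_*}$, where
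$$\mathcal Z_\xi=L^2(\xi,\infty)\cap\operatorname{ran}Q .$$
If $\xi_*=\infty$, we are done.

*Step 2: $\mathcal Z_\xi\subset\mathcal K$ for $\xi>\xi_*$.* For large $n$ we have $y(t_n,\xi)\ge x_n$. Hence, for $\phi\in\mathcal Z_\xi$,
$$|\ell(\phi)|=|\ell^{t_n}(\Phi(t_n)\phi)|\le e^{-x_n}\|e^{t_n\mathcal A}\phi\|\le Ce^{\varepsilon_-t_n-x_n}\to0 .$$
So $\ell=0$ and $\mathcal A=V$ on $\mathcal Z_\xi$. It follows that $\mathcal Z_\xi$ is $\mathcal A$-invariant. It has finite codimension in $L^2(\xi,\infty)$, so (H) gives $\mathcal Z_\xi\perp p_0$.

By (2.3), the restriction of $\mathcal A$ to $\mathcal Z_\xi$ is skew-adjoint. It is compact, and by Lemma 5 it has no nonzero eigenvalue. Therefore it vanishes, and $\mathcal Z_\xi\subset\mathcal K$.

Finally, a dense subspace meets a closed subspace of finite codimension in a dense subset of the latter. Hence $\bigcup_{\xi>\xi_*}\mathcal Z_\xi$ is dense in $\mathcal Z_{\xi_*}$, and $Q\chi\in\mathcal K$. ∎

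## 5. The solitons

*Soliton data* $(Y,A,w,l)$ of speed $c>0$ and order $N$ consist of:

* a Euclidean space $Y$ of dimension $N$;
* an operator $A$ on $Y$ with spectrum on the line $\operatorname{Re}\lambda=c$;
* a vector $w\in Y$, or a pair of vectors for (1.2), with $\langle(A+A^*)f,h\rangle=\langle w,f\rangle\cdot\langle w,h\rangle$;
* a linear functional $l$ whose kernel contains no nonzero $A$-invariant subspace.

Put
$$Y_k=\{f:\ l(A^{-i}f)=0\text{ for }1\le i<k\}.$$
The condition on $l$ gives $\dim Y_k=N+1-k$ for $1\le k\le N+1$. Also $A(Y_k\cap\ker l)=Y_{k+1}$, so $l\ne0$ on $Y_N$.

By Gram–Schmidt, choose an orthonormal basis $e_1(t),\dots,e_N(t)$, analytic in $t$, such that $e_k(t),\dots,e_N(t)$ span $e^{tA}Y_k$. Set
$$w_k(t)=\langle w,e_k(t)\rangle,\qquad l_k(t)=l\big(e^{-tA}e_k(t)\big),\qquad e^{-2x_k(t)}=2\sum_{i\ge k}l_i(t)^2,$$
with $x_{N+1}=\infty$. The *soliton* with these data is the $H^1$ function determined by
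$$\mathbf u-\mathbf u_x=\frac{w_k}{l_k}e^{-x}\ \text{ on }(x_k,x_{k+1}),\qquad \mathbf u-\mathbf u_x=0\ \text{ on }(-\infty,x_1). \tag{5.1}$$
If $l_k=0$, the corresponding interval is empty. This is a collision.

**Proposition 8.** The function (5.1) comes from a solution of (2.2). Under an isometric embedding $Y\subset L^2$, its initial state has $\mathcal A=A\oplus0$, $p=w$ and $\ell|_Y=l$. There are numbers $a_i(t)$ such that
$$\langle Ae_k(t),e_i(t)\rangle=a_i(t)l_k(t)\qquad(i\le k). \tag{5.2}$$
Collision times are isolated, and $x_k(t)=ct+O(\log t)$.

*Proof.* Since $A(Y_i\cap\ker l)=Y_{i+1}$, the functional $\langle A\,\cdot,e_i(t)\rangle$ on $e^{tA}Y_i$ is a multiple of $l\,e^{-tA}$. This is (5.2). In particular $2a_kl_k=w_k\cdot w_k$.

Let $I_k=(k-1,k)$ for $k<N$, and let $I_N=(N-1,\infty)$. Choose positive unit vectors $\theta_k\in L^2(I_k)$ and identify $e_k(0)$ with $\theta_k$. Define a state by
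$$(a,p,b)=(0,0,1)\ \text{ on }(-\infty,0),\qquad (a,p,b)=(a_k,w_k,l_k)(0)\,\theta_k\ \text{ on }I_k .$$
By (5.2) and (2.3), it has the stated $\mathcal A$, $p$ and $\ell$.

By Proposition 4, $\mathcal U(t)^*L^2(k-1,\infty)=e^{t\mathcal A}L^2(k-1,\infty)$. Therefore
$$\mathcal U(t)^*L^2(I_k)=\mathbb Re_k(t)\oplus\big(L^2(I_k)\ominus\mathbb R\theta_k\big).$$
Put $\theta_k(t)=\mathcal U(t)e_k(t)\in L^2(I_k)$. Then $p(t)=\sum w_k(t)\theta_k(t)$. By (3.6), $b=l_k(t)\theta_k(t)$ on $I_k$. The kernel of $\mathcal A(t)$ shows that $a=\sum a_k(t)\theta_k(t)$. This proves (5.1). When no $l_k(t)$ vanishes, the state is that of the multipeakon (5.1), up to relabeling and signs.

Next,
$$\sum_{i\ge k}l_i(t)^2=\max_{0\ne f\in Y_k}\frac{l(f)^2}{\|e^{tA}f\|^2}.$$
The norms $\|e^{\pm t(A-c)}\|$ grow at most polynomially, so $x_k=ct+O(\log t)$.

By analyticity it remains to exclude $l_k\equiv0$. In that case $b=0$ on $I_k$ for all $t$. There $R$ is independent of $\xi$, and $p\cdot p=p\cdot R=0$. Since $\dot x_k=e^{2x_k}R\cdot R$, we have $R\cdot R\neq0$ on some time interval. On that interval the two relations force $p=0$ on $I_k$, and then $\dot p=-aR$ forces $a=0$ there. So $\mathcal A(t)\theta_k(t)=0$, which contradicts the invertibility of $A$. ∎

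If $N=2$ and the eigenvalues are $c\pm i\omega$, then $e^{\pi A/\omega}=-e^{\pi c/\omega}$. Hence $\mathbf u(t+\pi/\omega,\,x+\pi c/\omega)=-\mathbf u(t,x)$. This is the breather.

## 6. Identification of the limit

Assume (H), and fix $c=c_j$. Choose $0<\varepsilon'<c<\varepsilon''$ so that $c$ is the only speed in $[\varepsilon',\varepsilon'']$. For $j=1$ we allow $\varepsilon''=\infty$, with $X_\infty=0$. Decompose orthogonally
$$L^2=X_+\oplus Y\oplus X_-\oplus\mathcal K,\qquad X_+=X_{\varepsilon''},\quad X_+\oplus Y=X_{\varepsilon'} .$$
The operator $\mathcal A$ is block triangular in this decomposition.

Let $P$ be the Riesz projection for the eigenvalues on $\operatorname{Re}\lambda=c$, and let $\pi_Y$ be the orthogonal projection onto $Y$. Put
$$d_-(\lambda)=d(\lambda)\prod_{\operatorname{Re}\lambda_i\ge c}(1-\lambda_i/\lambda)^{-1},$$
where the product runs over eigenvalues with multiplicity. Define $\mathbf u_j$ to be the soliton with data
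$$Y,\qquad A=\pi_Y\mathcal A|_Y,\qquad w=\pi_Yp_0,\qquad l=\ell\circ d_-(\mathcal A)P|_Y . \tag{6.1}$$

These are soliton data. Indeed, $P|_Y$ is an isomorphism onto $\operatorname{ran}P$, with $PA=\mathcal AP$ and $Pf-f\in X_+$ for $f\in Y$. The function $d_-$ has no zeros on $\sigma(A)$, so the condition on $l$ follows from (3.5).

**Proposition 9.** $\displaystyle\sup_{\varepsilon't\le x\le\varepsilon''t}|\mathbf u(t,x)-\mathbf u_j(t,x)|\to0$ as $t\to\infty$.

*Proof.* Take $t_n\to\infty$ and $\varepsilon't_n\le x_n\le\varepsilon''t_n$. We pass to subsequences freely. By Lemma 7, $\kappa_n$ converges weakly to a vector in $Y\oplus\mathcal K$. Call its $Y$-component $\kappa^1$. Then $\mathbf u(t_n,x_n)\to\langle w,\kappa^1\rangle$.

Normalize the functions of Lemma 6 by
$$F_n^1=F_n/d_-,\qquad G_n^1=d_-G_n .$$
By Montel's theorem they converge, locally uniformly off $\sigma(\mathcal A)$, to functions $F^1$ and $G^1$.

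*Step 1: $F^1$ is a polynomial in $1/\lambda$.* Let $\Theta_n=1-\Pi_n$ converge to $\Theta$ in the weak operator topology. By (3.3), for large $|\lambda|$,
$$\log F_n=-\frac{\operatorname{tr}\Theta_n(\mathcal A+\mathcal A^*)}{2\lambda}-\sum_{k\ge2}\frac{\operatorname{tr}\,(\Theta_n\mathcal A)^k}{k\lambda^k}.$$
Each trace converges to the same expression with $\Theta$. For $k\ge2$, this follows by approximating $\mathcal A$ in Hilbert–Schmidt norm by operators of finite rank.

By Lemma 7, the compression of $\Theta$ to $X_+\oplus Y\oplus X_-$ has the form $0\oplus C\oplus1$. Block triangularity splits the traces into a $Y$-part and an $X_-$-part. The same splitting with $\Theta=1$ shows that the $X_-$-part is $\log d_-$. Hence
$$F^1=\det(1-CA/\lambda).$$

*Step 2: $G^1$ is rational, with poles only in $\sigma(A)\cup\{0\}$.* The operator $(\lambda-\mathcal A)^{-1}-\lambda^{-1}$ is compact. So (3.7) gives
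$$F^1G^1=\langle(\lambda-A)^{-1}\kappa^1,\kappa^1\rangle+\frac{\frac12-\|\kappa^1\|^2}{\lambda}, \tag{6.2}$$
and $G^1$ is rational. By Lemma 6, its nonzero poles can only be eigenvalues with real part at least $c$. At an eigenvalue with real part greater than $c$, the coefficients of the principal part of $G_n$ are values of $\ell^{t_n,x_n}$ on bounded sequences in $X_+$. They tend to zero by Lemma 7(i).

*Step 3: coupling.* Put $l^n=e^{x_n}l\,e^{-t_nA}$. Write $P\kappa_n=P\kappa_n^1$ with $\kappa_n^1\in Y$, so that $\kappa_n^1\to\kappa^1$. Let $\varphi$ be holomorphic near $\sigma(A)$, and integrate over small circles around $\sigma(A)$. The definition of $G_n$ and (3.7) give
$$\oint\varphi\,G_n^1=l^n\big(\varphi(A)\kappa_n^1\big),\qquad l^n\big(F_n^1(A)f\big)=\langle Pf,\kappa_n\rangle\to\langle f,\kappa^1\rangle\quad(f\in Y). \tag{6.3}$$

Repeat Steps 1–3 for the soliton $\mathbf u_j$ at the same points $(t_n,x_n)$. For it, $X_\pm=0$ and $d_-=1$, so Lemma 7 is not needed. We obtain $\kappa^2$, $F^2$ and $G^2$, with $\mathbf u_j(t_n,x_n)\to\langle w,\kappa^2\rangle$. By Proposition 8, they satisfy (6.2) and (6.3) with the *same* functionals $l^n$.

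Combining the two relations in (6.3) eliminates $l^n$. For $i,k\in\{1,2\}$,
$$\oint\varphi\,F^iG^k=\lim_n\,l^n\big(F_n^i(A)\varphi(A)\kappa_n^k\big)=\langle\varphi(A)\kappa^k,\kappa^i\rangle .$$

*Step 4: uniqueness.* It follows that the rational function
$$F^iG^k-\langle(\lambda-A)^{-1}\kappa^k,\kappa^i\rangle$$
has no pole except $0$. Its expansion at infinity shows that its residue at $0$ is
$$\rho_{ik}=\tfrac12-\langle\kappa^i,\kappa^k\rangle .$$
Since $A$ is invertible, $\rho_{ik}$ is also the residue of $F^iG^k$ at $0$. Note that $\rho_{12}=\rho_{21}$ and $\rho_{ii}\ge0$.

Suppose $\rho_{12}\ne0$. Then $F^1G^2$ and $F^2G^1$ both have a pole at $0$. By (6.2), their product is
$$(F^1G^1)(F^2G^2)=\rho_{11}\rho_{22}\,\lambda^{-2}+O(\lambda^{-1}).$$
So both poles are simple, and $\rho_{12}^2=\rho_{11}\rho_{22}$.

In every case, therefore, $\rho_{12}\le\sqrt{\rho_{11}\rho_{22}}$. Hence
$$\|\kappa^1-\kappa^2\|^2=2\rho_{12}-\rho_{11}-\rho_{22}\le0 .$$
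Thus $\mathbf u(t_n,x_n)-\mathbf u_j(t_n,x_n)\to0$. ∎

**Proof of (1.5) under (H).** A soliton is bounded, and to the left and right of its peaks it is a multiple of $e^{x}$ and $e^{-x}$ respectively. So $\mathbf u_j$ tends to zero outside the cone of Proposition 9, both uniformly and in $H^1$. Cover $\{x\ge\varepsilon t\}$ by finitely many such cones. If no speed exceeds $\varepsilon$, apply Lemma 7(ii) to the components of $p_0$. ∎

## 7. Nondegeneracy: end of the proof of Theorem 3

We work with the initial state, for which $b=e^{-\xi}>0$. Put $\mathbf X=(a,p,b)$ and
$$[\mathbf X,\tilde{\mathbf X}]=p\cdot\tilde p-a\tilde b-b\tilde a .$$
This form has signature $(2,1)$ in the scalar case and $(2,2)$ for the system. The vector $\mathbf X$ is null.

Define functions $\beta_k$ by $\ell(V^k\phi)=\int\beta_k\phi$, and put $\beta_{-1}=0$. By Fubini's theorem and the estimates of Lemma 5,
$$\beta_k=[\mathbf X,M_k],\qquad M_0=(-1,0,0),\qquad M_k(\xi)=\int_\xi^\infty\mathbf X\beta_{k-1}\quad(k\ge1).$$

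Let $\mathcal Z\subset L^2(\xi,\infty)$ be a subspace as in (H). On it $\mathcal A=V$, so every $\beta_k$ is orthogonal to $\mathcal Z$. The restrictions of the $\beta_k$ to $(\xi,\infty)$ therefore span a finite-dimensional space. The transpose of $V$ acts on this space and is quasinilpotent by Lemma 5. Hence
$$\beta_r=0\ \text{ on }(\xi,\infty)\quad\text{for some }r\ge1. \tag{7.1}$$

**Case 1: the scalar equation.** We show by induction on $r$ that (7.1) implies $p\in\operatorname{span}(\beta_0,\dots,\beta_{r-1})$ on $(\xi,\infty)$. This gives (H).

We may assume $\beta_{r-1}\not\equiv0$ there. Let $\xi_1\le\infty$ be the supremum of its support. Differentiating and using the limits at $+\infty$, we find for $s>\xi$
$$[M_r,M_r](s)=0,\qquad[M_r,M_{r-1}](s)=\int_s^\infty\beta_{r-1}^2 .$$
So on $(\xi,\xi_1)$ the vector $M_r$ is nonzero, null and orthogonal to $\mathbf X$. In signature $(2,1)$ this forces $\mathbf X$ to be parallel to $M_r$. Since $M_r'$ is parallel to $\mathbf X$, their common direction is constant.

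Thus $\mathbf X=b\mathbf X_0$ on $(\xi,\xi_1)$ for a constant null vector $\mathbf X_0$. Each $[\mathbf X_0,M_k]$ is then constant there. So $p$ and all the $\beta_k$ are constant multiples of $b$ on $(\xi,\xi_1)$. In particular, $\beta_{r-1}$ is a nonzero multiple of $b1_{(\xi,\xi_1)}$ on $(\xi,\infty)$.

If $\xi_1=\infty$, as happens when $r=1$, we are done. Otherwise the induction hypothesis gives a combination of $\beta_0,\dots,\beta_{r-2}$ equal to $p$ on $(\xi_1,\infty)$. On $(\xi,\infty)$ it differs from $p$ by a multiple of $\beta_{r-1}$.

**Case 2.** If $m_0=n_0=0$ on $(\xi,\infty)$, then $p$ is a multiple of $e^{-x}$ there, and there is nothing to prove. Otherwise $(\xi,\infty)$ contains an interval $I$ on which $m_0$ and $n_0$ are continuous and nonvanishing. We show that this contradicts (7.1).

For $k\ge1$ the sum $\sum_{i=0}^{2k}(-1)^i[M_i,M_{2k-i}]$ has zero derivative and vanishes at $+\infty$. So it vanishes identically. By (7.1) there is a largest $k$ with $M_k\not\equiv0$ on $I$. Then $\beta_k=0$ on $I$, so $k\ge1$, and the vanishing sum gives $[M_k,M_k]=0$ on $I$.

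Put $\mathbf N=\mathbf X/b$. Since $M_k'$ is parallel to $\mathbf N$, we have on $I$
$$[\mathbf N,M_k]=[\mathbf N',M_k]=[\mathbf N,\mathbf N']=0,\qquad[\mathbf N',\mathbf N']=e^{2x}m_0n_0\ne0 .$$
In the nondegenerate plane $\mathbf N^\perp/\mathbb R\mathbf N$, a null vector orthogonal to a non-null vector is zero. Hence $M_k=\mu\mathbf N$ for a scalar function $\mu$. But $M_k'$ is parallel to $\mathbf N$ while $\mathbf N'$ is not, so $\mu=0$. This is the contradiction.

**Case 3.** The topology of $\Sigma$ is that of convergence of $u,v$ in $H^1$ and of $u_xv_x$ in $L^2$, and $\Sigma$ is complete. By the estimates of Lemma 5, for integers $r$ and $\xi$ the set of data with $\beta_r=0$ on $(\xi,\infty)$ is closed.

This set has empty interior. Indeed, we can cut off any datum far to the right, add the same small smooth bump to both components further right, and apply the argument of Case 2. Baire's theorem completes the proof.

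**A counterexample without (H).** Let $h$ be Lipschitz on $[0,1]$, with $|h'|=1$ almost everywhere and with $h'$ changing sign infinitely often. Put $\mathbf u_0=(e^h,e^{-h})$ on $[0,1]$. Extend it continuously by multiples of $e^{x}$ on the left and of $e^{-x}$ on the right.

On $(0,1)$ we have $p\cdot p=0$ and $p\cdot\mathbf u_0=1$. The solution of (2.2) is therefore as follows:

* for $\xi<0$, it is independent of time;
* for $0<\xi<1$, it is $a=0$, $p=p_0$, $b=e^{-\xi-t}$;
* for $\xi>1$, it agrees with the solution for the single peakon $\mathbf u_0(1)e^{-|x-1-t|}$.

Thus $\mathbf u(t,x)=\mathbf u_0(x-t)$. Its momentum has infinite support. So $\mathbf u_0$ is not a locally uniform limit of multipeakons with a bounded number of peaks, and (1.5) fails for $\varepsilon<1$. This completes the proof of Theorem 3. ∎

## 8. Proof of Theorem 1

By Section 7, condition (H) holds, so Proposition 9 applies.

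### Convergence in $H^1$

For $f\in H^1$ and a scalar soliton $u_j$, formula (5.1) gives
$$\langle f,u_j\rangle_{H^1}=\sum_{l_k\ne0}\frac{w_k}{l_k}\int_{x_k}^{x_{k+1}}e^{-x}(f-f')\,dx .$$
The $k$-th term is bounded by $|w_k|\,\|f\|_{H^1}$. Since the integrand is $-(e^{-x}f)'$, it is also bounded by $2|w_k/l_k|e^{-x_k}\max_i|f(x_i)|$. By (5.2),
$$w_k^2e^{-x_k}/|l_k|=2|a_k|e^{-x_k}\le2\sqrt2\,\|A\| .$$
Multiplying the two bounds gives, uniformly in time,
$$|\langle f,u_j\rangle_{H^1}|^2\le C\,\|f\|_{H^1}\max_i|f(x_i)| .$$
With Proposition 9, this shows that $\langle u-u_j,u_j\rangle_{H^1}\to0$, and that $\langle u_i,u_j\rangle_{H^1}\to0$ for $i\ne j$.

By (2.1), $\|u(t)\|_{H^1}=\|u_0\|_{H^1}$ and $\|u_j\|_{H^1}^2=\|w\|^2=2\operatorname{tr}A=2N_jc_j$. Hence
$$\Big\|u-\sum_{j\le J}u_j\Big\|_{H^1}^2\to\|u_0\|_{H^1}^2-2\sum_{j\le J}N_jc_j. \tag{8.1}$$

At $x=\varepsilon t$, Lemma 7 shows that $\Pi p_0$ converges to the orthogonal projection of $p_0$ onto $X_\varepsilon$. By (2.1),
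$$\limsup_{t\to\infty}\|u\|^2_{H^1(\varepsilon t,\infty)}\le2\sum_{c_j>\varepsilon}N_jc_j .$$
The solitons with $c_j>\varepsilon$ tend to zero in $H^1(-\infty,\varepsilon t)$. Expanding the square on $(\varepsilon t,\infty)$ therefore proves (a).

### Absence of radiation

Let $\tau=\|p_0\|^2-2\sum_jN_jc_j$. By (8.1), $\tau\ge0$, and (b) follows once we prove that $\tau=0$.

For a multipeakon $u_0=\sum m_ie^{-|x-x_i|}$ with increasing $x_i$, we have
$$\mathcal A=2\sum_{i,k}\big(1+\operatorname{sgn}(i-k)\big)m_im_k\,\langle\cdot,k_{x_k}\rangle\,k_{x_i}. \tag{8.2}$$
To check this, compare the symmetric parts and the kernels for $\xi<\eta$. In particular, $\mathcal A$ then has finite rank.

We claim that (1.4) implies
$$s_n(\mathcal A)=o(1/n), \tag{8.3}$$
where $s_n$ denotes the singular values. We need two estimates.

First, the operator with kernel $f(\xi)h(\eta)1_{\eta<\xi}$ has $s_{n+1}\le\|f\|\|h\|/n$. To see this, normalize $f$ and $h$, and split $\mathbb R$ into $n$ intervals on which $\int(f^2+h^2)=2/n$, as in [LLY]. The diagonal blocks have norm at most $1/n$, and the rest has rank at most $n$.

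Second, let $\gamma_k=\|g\|_{L^2(k,k+1)}$. The operator with kernel $g(\xi)e^{\xi-\eta}1_{\xi<\eta}$ has $s_n\le Cn^{-1}\sum_k\gamma_k$. To see this, fix $\delta>0$.

* The rows in unit intervals with $\gamma_k\le\delta$ form an operator of norm at most $C\delta$, by Young's inequality on $\mathbb Z$.
* Split every other unit interval into $n_k=\lceil\gamma_k/\delta\rceil$ pieces on which $\int(g^2/\gamma_k^2+1)=2/n_k$. The diagonal blocks have norm at most $\delta$, and the rest has rank at most $2\sum\gamma_k/\delta$.

Let $|\!|\!|p|\!|\!|^2=\sum_k\|p\|^2_{L^4(k,k+1)}$. By (1.4), $|\!|\!|p_0|\!|\!|<\infty$. The two estimates show that the Lax operators of $p_0$ and $\tilde p_0$ satisfy
$$n\,s_n(\mathcal A-\tilde{\mathcal A})\le C\big(|\!|\!|p_0|\!|\!|+|\!|\!|\tilde p_0|\!|\!|\big)\,|\!|\!|p_0-\tilde p_0|\!|\!| .$$
Compactly supported step functions multiplied by $e^{-x}$ are dense in this norm, and they come from multipeakons. This proves (8.3).

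By (2.3), all eigenvalues $\lambda_i$ have nonnegative real part. So for $s>0$ the product formula for $\det_2$ gives
$$|d(-1/s)|=e^{s\|p_0\|^2/2}\prod_i|1+s\lambda_i|\,e^{-s\operatorname{Re}\lambda_i}\ge e^{s\tau/2}.$$
On the other hand, $\mathcal A=S+\frac12\langle\cdot,p_0\rangle p_0$ with $S$ skew-adjoint and $s_n(S)=o(1/n)$. By (3.2),
$$|d(-1/s)|\le\big(1+\tfrac s2\|p_0\|^2\big)\prod_n\big(1+s^2s_n(S)^2\big)^{1/2}=e^{o(s)}\qquad(s\to\infty).$$
Hence $\tau=0$. ∎

## 9. Proof of Corollary 2

By (8.2), the nonzero eigenvalues of a multipeakon are those of the matrix $\mathsf{TPEP}$, where
$$\mathsf T_{ik}=1+\operatorname{sgn}(i-k),\qquad\mathsf P=\operatorname{diag}(m_i),\qquad\mathsf E_{ik}=e^{-|x_i-x_k|}.$$
We use two facts from [HLS, Theorem 4.5 and (4.19)]. If all $m_i>0$, then the multipeakon solution is global, with positive amplitudes and no collisions. In that case the eigenvalues of $\mathsf{TPEP}$ are positive and simple.

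**(a)** Truncating and discretizing $m_0$ approximates $u_0$ in $\mathcal E$ by positive multipeakons. Their evolutions are Lipschitz and hence are the conservative ones. By continuous dependence, $u\ge0$ for all time. Their Lax operators converge to $\mathcal A$ in norm, so $\sigma(\mathcal A)$ is real.

For the soliton $u_j$, the operator $A-c$ is therefore nilpotent. The subspaces $e^{tA}Y_k=e^{t(A-c)}Y_k$ have Plücker coordinates polynomial in $t$. So they converge as $t\to\infty$, and their limits are $A$-invariant. By (5.2),
$$a_il_k\to0\quad(i<k),\qquad a_il_i\to c .$$
Hence $l_k/l_i\to0$ for $i<k$, and $w_i^2\to2c$. It follows that $x_{i+1}-x_i\to\infty$ and
$$|u_j(t,x_i)|=\Big|e^{x_i}\sum_{k\ge i}l_kw_k\Big|\to\sqrt c .$$
Since $u\ge0$, Proposition 9 gives $u_j(t,x_i)\to+\sqrt c$. For large $t$, then, $u_j(t)$ is a positive multipeakon, and its eigenvalues are simple. They all equal $c$, so $N_j=1$.

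**(b)** Fix $u_*\in H^s$ and $\delta>0$ such that no eigenvalue of $u_*$ has modulus $\delta$. On a small ball of $\mathcal E$ around $u_*$, the number of eigenvalues $\lambda_i$ with $|\lambda_i|>\delta$ is constant. Form the product
$$D=\prod(\lambda_i+\lambda_j-\lambda_k-\lambda_l)$$
over all ordered pairs of distinct multisets $\{i,j\}\ne\{k,l\}$. It is symmetric in these eigenvalues, so it is real analytic on the ball. Where $D\ne0$, these eigenvalues are simple, and two of them have the same real part only if they are conjugate.

For some $N$, the ball contains an open family of $N$-peakons. The corresponding product over all eigenvalues of $\mathsf{TPEP}$ is analytic in the amplitudes and the ordered positions. It is not identically zero, because the eigenvalues tend to the numbers $m_i^2$ as the peaks separate. Hence $D\not\equiv0$.

The intersection of the ball with $H^s$ is convex and dense in the ball. So $D\ne0$ on a subset of this intersection that is open and dense in the $H^s$ topology. Since $u_*$ is arbitrary and $\delta$ can be taken arbitrarily small, Baire's theorem gives (b). ∎

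## References

[CCCS] H. Cai, G. Chen, R. M. Chen, Y. Shen, *Lipschitz metric for the Novikov equation*, Arch. Ration. Mech. Anal. 229 (2018).

[CCL] G. Chen, R. M. Chen, Y. Liu, *Existence and uniqueness of the global conservative weak solutions for the integrable Novikov equation*, Indiana Univ. Math. J. 67 (2018).

[CS] X.-K. Chang, J. Szmigielski, *On the multipeakon system of a two-component Novikov equation*, arXiv:2312.12221.

[E] J. Eckhardt, *Unique solvability of a coupling problem for entire functions*, arXiv:1608.07867.

[ET] J. Eckhardt, G. Teschl, *On the isospectral problem of the dispersionless Camassa–Holm equation*, arXiv:1205.5831; *A coupling problem for entire functions and its application to the long-time asymptotics of integrable wave equations*, arXiv:1305.2487.

[HLS] A. N. W. Hone, H. Lundmark, J. Szmigielski, *Explicit multipeakon solutions of Novikov's cubically nonlinear integrable Camassa–Holm type equation*, Dyn. Partial Differ. Equ. 6 (2009), 253–289; arXiv:0903.3663.

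[HQ] C. He, C. Qu, *Global conservative weak solutions for the two-component Novikov equation*, J. Math. Phys. 62 (2021).

[K] M. Kardell, *New Phenomena in the World of Peaked Solitons*, thesis, Linköping University, 2016 (including joint work with H. Lundmark).

[KR1] K. H. Karlsen, Ya. Rybalko, *Global semigroup of conservative weak solutions of the two-component Novikov equation*, 2025.

[KR2] K. H. Karlsen, Ya. Rybalko, *Generic regularity and Lipschitz metric for a two-component Novikov system*, arXiv:2512.13305.

[Li] L.-C. Li, *Factorization problem on the Hilbert–Schmidt group and the Camassa–Holm equation*, arXiv:math/0601156; *Long time behaviour for a class of low-regularity solutions of the Camassa–Holm equation*, arXiv:0712.3229.

[LLY] S. Liu, Z. Luo, Z. Yin, *A characterization of wave breaking for the Novikov equation on the real line in terms of the initial momentum*, arXiv:2612.12294.

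[P] J. M. Palacios, *Asymptotic stability of peakons for the Novikov equation*, arXiv:2001.01611; *Orbital and asymptotic stability of a train of peakons for the Novikov equation*, arXiv:2004.03599.

[S] B. Simon, *Trace Ideals and Their Applications*, 2nd ed., AMS, 2005.

[Sy] W. W. Symes, *The QR algorithm and scattering for the finite nonperiodic Toda lattice*, Physica D 4 (1982).

[YF] Y. Yang, E. Fan, *Long-time asymptotic behavior for the Novikov equation in solitonic regions of space time*, arXiv:2105.10085.
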